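\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\CO}{\mathcal{CO}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\PD}{PD}

\begin{document}

\title[$C^0$-continuous quasimorphisms and blow-ups]{$C^0$-continuous quasimorphisms, bulk deformations and two-point blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blow up any closed symplectic manifold of dimension at least four at two points, with the same small size. We prove that the Hamiltonian diffeomorphism group of the result carries a continuum of linearly independent homogeneous quasimorphisms that are $C^0$-continuous and Hofer Lipschitz. No monotonicity, rationality or semipositivity is assumed. The main step holds on every closed symplectic manifold: if a field factor of quantum cohomology varies analytically with a bulk parameter, then the differences of the associated Entov--Polterovich quasimorphisms descend from the universal cover and are $C^0$-continuous.
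\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A real function $\mu$ on a group is a \emph{homogeneous quasimorphism} if $\mu(fg)-\mu(f)-\mu(g)$ is bounded and $\mu(f^k)=k\mu(f)$ for all $k\in\Z$. For a closed symplectic manifold $X$, the group $\Ham(X)$ and its universal cover $\widetilde{\Ham}(X)$ are perfect \cite{Ban}, so quasimorphisms take the place of real characters.

Entov--Polterovich \cite{EP} obtained quasimorphisms on $\widetilde{\Ham}(X)$ from field factors of quantum cohomology. Usher \cite{Ush} and Fukaya--Oh--Ohta--Ono \cite{FOOO19} extended the construction to arbitrary closed $X$ and to bulk-deformed quantum cohomology. These quasimorphisms are Hofer Lipschitz. They need not descend to $\Ham(X)$, and when they do, the Calabi property prevents them from being $C^0$-continuous \cite{EPP}. This paper shows how to remove both defects without monotonicity.

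\section{Main results}

\subsection{Homogeneous quasimorphisms}

Entov--Polterovich--Py \cite{EPP} raised the following question for $S^2$, and Kawamoto \cite{Kaw1,Kaw3} took it up for general manifolds.

\begin{question}\label{q}
For which closed symplectic manifolds $X$ does $\Ham(X)$ carry a non-zero homogeneous quasimorphism that is both $C^0$-continuous and Hofer Lipschitz?
\end{question}

The main theorem of \cite{Kaw1} gives one such quasimorphism for each of the quadrics $Q^2$ and $Q^4$, and the same paper treats certain monotone products. In \cite{Kaw3} this was extended to all quadrics and three del Pezzo surfaces; see also the remark on $\C P^n$ there. The case of $S^2$ was settled by Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith \cite{CGHMSS}, who found infinitely many. All these manifolds are monotone. We show that every closed symplectic manifold of dimension at least four is two blow-ups away from an example.

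\begin{theo}\label{main}
For every $n\geq2$ there is a constant $\kappa_n$ with the following property. Let $(M,\omega)$ be any closed connected symplectic $2n$-manifold, and let $a>0$ be such that $M$ contains a closed symplectic ball of capacity $\kappa_na$. Let $X$ be the blow-up of $M$ at two points of this ball, both of size $a$ (see Section \ref{model}). Then there is a continuum of linearly independent homogeneous quasimorphisms
\[
\mu_s:\Ham(X)\to\R,
\]
each $C^0$-continuous and $1$-Lipschitz for the Hofer metric.
\end{theo}

\begin{remark}
\begin{enumerate}
\item For a given $M$, every sufficiently small $a$ is allowed. Unless $M$ is symplectically aspherical, $X$ is monotone for at most one value of $a$.
\item Blow-ups were known to carry a Calabi quasimorphism on $\widetilde{\Ham}$ \cite{Ush}. The quasimorphisms above are differences of Calabi quasimorphisms.
\item The theorem is not a complete answer to Question \ref{q}. We do not decide whether $M$ itself, or its one-point blow-up, is always an example. The equality of the two sizes is needed in our proof of non-triviality, though not in that of continuity.
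\end{enumerate}
\end{remark}

\subsection{Continuity without monotonicity}

In \cite{Kaw1}, continuity comes from a bound on the spectral norm near the identity \cite{Kaw2}, which uses the proportionality of action and index. Without monotonicity, a difference of two Entov--Polterovich quasimorphisms need not even vanish on loops; this happens for a small blow-up of $\C P^2$ (see \cite{OT}). We therefore compare quasimorphisms that lie in one analytic family.

Let $\Lambda$ be the universal Novikov field, $\nu$ its valuation, and $\Lambda_+=\{\nu>0\}$. Fix $\alpha\in H^2(X;\C)$. For $t\in\Lambda_+$, let $*_t$ be the quantum product with bulk $t\alpha$. A \emph{family of field factors} is a power series
\[
e_t=\sum_{k\geq0}e^{(k)}t^k,\qquad e^{(k)}\in H^{even}(X;\Lambda),\qquad \inf_k\nu(e^{(k)})>-\infty,
\]
such that $e_t*_te_t=e_t$ and $e_t*_tH^*(X;\Lambda)=\Lambda e_t\neq0$ for all $t\in\Lambda_+$. Let $\zeta_t:\widetilde{\Ham}(X)\to\R$ be the quasimorphism associated with $e_t$.

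\begin{theo}\label{general}
Let $X$ be any closed connected symplectic manifold with a family of field factors. For every $t\in\Lambda_+$, the difference $\zeta_t-\zeta_0$ descends to $\Ham(X)$, where it is $C^0$-continuous and $1$-Lipschitz for the Hofer metric.
\end{theo}

\begin{remark}
This also applies to $Q^2=S^2\times S^2$. The generators of its quantum cohomology satisfy $u_j^2=Te^{\alpha_jt}$ with $\alpha_j\in\C$, so the four idempotents $\frac14\prod_j(1\pm T^{-1/2}e^{-\alpha_jt/2}u_j)$ are families of field factors. The disjoint superheavy tori of \cite{FOOO12,FOOO19} are detected by bulks of the form $T^s\alpha$. Hence the single quasimorphism of \cite{Kaw1} on $\Ham(Q^2)$ can be replaced by a continuum.
\end{remark}

\subsection{Application}

Let $\overline{\Ham}(X)$ be the closure of $\Ham(X)$ in the homeomorphism group. The second statement below concerns a question of Le Roux, answered for $Q^2$ and $Q^4$ in \cite{Kaw1}.

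\begin{corol}\label{app}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The $\mu_s$ extend to continuous homogeneous quasimorphisms on $\overline{\Ham}(X)$. This group has infinite-dimensional second bounded cohomology and no dense conjugacy class.
\item The complement of any Hofer ball in $\Ham(X)$ has non-empty $C^0$-interior.
\end{enumerate}
\end{corol}

\subsection{Strategy of the proof and structure of the paper}

Section \ref{prelim} collects the background. The proof of Theorem \ref{main} then has two parts.

Part 1 proves Theorem \ref{general}. The $\phi\times\phi^{-1}$ trick of Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}, also used in \cite{Kaw2}, shows that a $C^0$-small diffeomorphism has a bounded number of long bars. An argument of Kislev--Shelukhin and Shelukhin \cite{KS,Sh} bounds the lengths of the bars belonging to a field factor. We then write a spectral invariant as a total bar length minus the valuation of a minor. The minors are analytic in $t$, and together with duality this bounds $\zeta_t-\zeta_0$ by a multiple of the number of long bars.

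Part 2 proves independence by finding disjoint superheavy tori. The mechanism is the one found for $S^2\times S^2$ in \cite{FOOO12} and developed by Vianna \cite{Via} and Sun \cite{Sun}. The tori and their disc counts are of the kind studied in \cite{Aur,AAK}. Discs leaving the local model may have non-positive Maslov index, and we compensate for them with a small bounding cochain.

\section{Preliminaries}\label{prelim}

The time variable is $\tau$, and $\phi_H$ is the time-one map of $H$. The Hamiltonians $H\#G$ and $\overline H$ generate the product and inverse isotopies. Before composing Hamiltonians we reparametrize them to vanish near $\tau=0,1$.

\subsection{Hofer and $C^0$ topologies}

The Hofer distance from $\phi$ to $\psi$ is the infimum of $\int_0^1(\max H_\tau-\min H_\tau)\,d\tau$ over all $H$ with $\phi_H=\psi^{-1}\phi$. The $C^0$-topology is that of uniform convergence. The first assertion below is due to Shtern.

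\begin{prop}[{\cite[Propositions 1.3, 1.4]{EPP}}]\label{shtern}
A homogeneous quasimorphism on a topological group is continuous if it is bounded near the identity. A continuous homogeneous quasimorphism on a dense subgroup extends to one on the whole group.
\end{prop}

\subsection{Linear algebra over the Novikov ring}

Elements of $\Lambda$ are series $\sum a_jT^{\lambda_j}$ with $a_j\in\C$ and real exponents $\lambda_j\to+\infty$. The valuation $\nu$ is the least exponent, and $\Lambda_0=\{\nu\geq0\}$. For a vector or matrix, $\nu$ is the minimum over the entries. We write $O(T^R)$ for anything of valuation at least $R$; for a power series in $t$ this refers to all coefficients. A power series is \emph{bounded} if it is $O(T^R)$ for some $R\in\R$. It can then be evaluated on $\Lambda_+$. We use four elementary facts.

\smallskip\noindent\textbf{(A1)} Let $F=\sum F_kt^k$ be bounded and $s>0$. For all but finitely many $c\in\C^*$,
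\[
\nu(F(cT^s))\leq\nu(F(u))\quad\text{whenever }\nu(u)\geq s.
\]
Indeed, for $F\ne0$ the right side is at least $\min_k(\nu(F_k)+ks)$. The left side equals this minimum unless $c$ is a root of a certain non-zero polynomial.

\smallskip\noindent\textbf{(A2)} A matrix $d$ of rank $k$ over $\Lambda_0$ has a Smith normal form with non-zero entries $T^{\beta_1},\dots,T^{\beta_k}$. We call the $\beta_j\ge0$ its \emph{exponents}. Those smaller than $s$, with their multiplicities, depend only on $d$ modulo $T^s$. For a vector $\xi$ over $\Lambda$ outside the span of the columns, the normal form gives
\begin{equation}\label{minor}
\sup_x\nu(\xi-dx)=v_{k+1}(d\,|\,\xi)-\sum_j\beta_j .
\end{equation}
Here $x$ runs over vectors over $\Lambda$, and $v_{k+1}(d\,|\,\xi)$ is the least valuation of a minor of size $k+1$ of the augmented matrix.

\smallskip\noindent\textbf{(A3)} Let $g(V)$ be the least number of generators of a $\Lambda_0$-module $V$. It does not increase on passing to a quotient or to a finitely generated submodule, because finitely generated submodules of $\Lambda_0^N$ are free of rank at most $N$. If $0\to V'\to V\to V''\to0$ is an exact sequence of finitely generated modules, then
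\begin{equation}\label{ext}
g(T^{2\delta}V)\leq g(T^\delta V')+g(T^\delta V'').
\end{equation}
To see this, lift generators of $T^\delta V''$ to $v_i\in V$. Then $T^\delta V\subset\langle v_i\rangle+V'$, so $T^{2\delta}V\subset\langle v_i\rangle+T^\delta V'$.

\smallskip\noindent\textbf{(A4)} A finite free $\Z/2$-graded complex $C$ over $\Lambda_0$ is a direct sum of copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^{\beta_j}}\Lambda_0$, called \emph{bars} of length $\beta_j$ (see \cite{UZ}). Put $n_\delta(C)=\rank C-2\#\{j:\beta_j\leq\delta\}$. Then
\begin{equation}\label{tensor}
g(T^\delta H(C))\leq n_\delta(C)\leq2g(T^\delta H(C)),\qquad n_\delta(C\otimes C')=n_\delta(C)\,n_\delta(C').
\end{equation}
The equality holds because the tensor product of bars of lengths $\beta,\beta'$ consists of two bars of length $\min(\beta,\beta')$.

\subsection{Hamiltonian Floer homology with bulk}

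The product $*_t$ weights spheres of class $A$ by $T^{\omega(A)}e^{t\alpha(A)}$. For non-degenerate $H$, let $C(H)$ be the part of the Floer complex with action at most $0$. It is a free $\Lambda_0$-module with one generator for each contractible $1$-periodic orbit. Let $\partial_t$ be the differential with bulk $t\alpha$, and put
\[
V_t(H)=H(C(H),\partial_t),\qquad V_t(0)=H^*(X;\Lambda_0).
\]
We use the following standard properties.

\smallskip\noindent\textbf{(F1)} The entries of $\partial_t$ lie in $\Lambda_0[[t]]$. The PSS isomorphism $H^*(X;\Lambda)\to V_t(H)\otimes\Lambda$ is induced by a map to cycles whose entries are bounded series.

\smallskip\noindent\textbf{(F2)} If $H,G$ are non-degenerate and $\int_0^1\max|H_\tau-G_\tau|\,d\tau<\delta/2$, then multiplication by $T^\delta$ on $V_0(H)$ factors through $V_0(G)$, by continuation maps.

\smallskip\noindent\textbf{(F3)} The pair of pants makes $V_t(H)$ a unital bimodule over $(V_t(0),*_t)$. It also multiplies $V_t(H)$ and $V_t(\overline H)$, in either order, into $V_t(0)$. These products are associative, and over $\Lambda$ they correspond to $*_t$ under PSS. An even class acts by a chain map with entries in $\Lambda_0[[t]]$, depending linearly on the class.

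\smallskip\noindent\textbf{(F4)} There is $\hbar>0$, depending only on $X$, such that for zero bulk and suitable almost complex structures, the complex of $H\oplus\overline H$ on $X\times X$ agrees modulo $T^\hbar$ with $C(H)\otimes C(\overline H)$.

\smallskip
For the constructions on a general closed $X$, see \cite[Part 2]{FOOO19} and \cite{Ush}; for zero bulk see also \cite{UZ,BX}. The maps and chain homotopies in (F2) and (F3) satisfy the usual energy estimates, which is why these statements hold over $\Lambda_0$. The coefficient of $t^k$ counts the same solutions with $k$ insertions of $\alpha$, and so obeys the same estimates.

For (F4), take generic time-dependent structures close to a fixed one, and take $\hbar$ below the areas of their non-constant spheres. Trajectories of energy less than $\hbar$ have no bubbles, are regular, and are counted geometrically. For split data, such a trajectory of index one has index one in one factor and is stationary in the other.

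\subsection{Quasimorphisms via spectral invariants}

For $u\neq0$ in $H^*(X;\Lambda)$, the spectral invariant $\rho_t(H,u)$ is the least $\lambda$ such that $T^\lambda\mathrm{PSS}(u)$ lies in the image of $V_t(H)$. We use the sign conventions of \cite{EP}. By \cite{FOOO19,Ush}, $\rho_t$ extends to all Hamiltonians, depends only on the class in $\widetilde{\Ham}(X)$ when $H$ has mean zero, and satisfies
\begin{gather*}
\textstyle\int_0^1\min(H_\tau-G_\tau)\,d\tau\leq\rho_t(H,u)-\rho_t(G,u)\leq\int_0^1\max(H_\tau-G_\tau)\,d\tau,\\
\rho_t(0,u)=-\nu(u),\qquad \rho_t(H\#G,u*_tv)\leq\rho_t(H,u)+\rho_t(G,v),\\
\textstyle\rho_t(H,u)=\sup_{v\ne0}\big\{-\nu\big(\int_Xu*_tv\big)-\rho_t(\overline H,v)\big\}.
\end{gather*}

Let $e_t=O(T^{-K})$, $K\geq0$, be a family of field factors, and write $\rho_t(H)=\rho_t(H,e_t)$. If $e_t*_tv=\lambda e_t$ with $\lambda\neq0$, then $\nu(\int e_t*_tv)\geq\nu(\lambda)-K$ and $\rho_t(\overline H)-\nu(\lambda)\leq\rho_t(\overline H,v)+K$. The properties above therefore give
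\begin{equation}\label{dual}
0\leq\rho_t(H)+\rho_t(\overline H)\leq2K .
\end{equation}
The limit $\zeta_t(H)=\lim_k\rho_t(H^{\#k})/k$, taken on Hamiltonians of mean zero, is a homogeneous quasimorphism on $\widetilde{\Ham}(X)$ \cite[Theorem 1.1]{FOOO19}. Subadditivity and \eqref{dual} give
\begin{equation}\label{hom}
\rho_t(H)-2K\leq\zeta_t(H)\leq\rho_t(H),
\end{equation}
and the first property gives
\begin{equation}\label{lip}
\textstyle\int_0^1\min G_\tau\,d\tau\leq\zeta_t(H\#G)-\zeta_t(H)\leq\int_0^1\max G_\tau\,d\tau .
\end{equation}

\subsection{Lagrangian Floer cohomology and superheaviness}\label{lag}

Let $L\subset X$ be a Lagrangian torus with its standard spin structure and a local system with holonomy in $\Lambda_0^\times$. Represent $\alpha$ by a form vanishing near $L$, and set
\[
y^B=T^{\omega(B)}e^{t\alpha(B)}\operatorname{hol}(\partial B),\qquad B\in H_2(X,L).
\]
By \cite{FOOO09,Fuk}, $H^*(L;\Lambda_0)$ has a unital filtered $A_\infty$-structure $\m_k=\sum_By^B\m_{k,B}$. Here $B$ runs over sums of classes of stable holomorphic discs, and $\m_{k,B}$ has degree $2-k-\mathrm{Maslov}(B)$. Moreover $\m_{1,0}=0$, and $\m_{2,0}$ is the wedge product up to sign.

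Inserting $b\in H^{odd}(L;\Lambda_+)$ in all possible ways gives operations $\m_k^b$. If $\m_0^b\in\Lambda_0\cdot1$, then $b$ is a \emph{weak bounding cochain}. In that case there is a linear closed-open map $\CO$ from $H^*(X;\Lambda)$ to the cohomology of $\m_1^b$ over $\Lambda$. It counts discs with one additional interior insertion.

\begin{theo}[{\cite[Theorem 1.6 and Part 4]{FOOO19}}]\label{heavy}
If $e_t$ is the unit of a field factor and $\CO(e_t)\neq0$, then $L$ is superheavy. In particular, $\zeta_t(F)=F|_L$ for every $F\in C^\infty(X)$ that is constant on $L$.
\end{theo}

Suppose that all non-constant stable discs of area less than $R$ have Maslov index at least two, and that those of index two are smooth and regular. Let $n_B$ be the signed number of the latter through a point of $L$, and put $W=\sum n_By^B$. Let $\chi_i$ be a basis of $H^1(L;\Z)$, and put $\partial_iy^B=\chi_i(\partial B)y^B$. The degrees and the divisor axiom \cite{Cho2,Fuk} give, modulo $T^R$ and up to overall signs,
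\begin{equation}\label{low}
\m_0=W\cdot1,\quad \m_1(\chi_i)=\partial_iW\cdot1,\quad \m_2(\chi_i,\chi_j)+\m_2(\chi_j,\chi_i)=\partial_i\partial_jW\cdot1 .
\end{equation}
For the same reasons, a closed $2$-form $\eta$ vanishing near $L$ satisfies
\begin{equation}\label{co}
\CO(\eta)=\pm\sum n_B\,\eta(B)\,y^B\cdot1+O(T^{\min(R,\nu(b))}).
\end{equation}

\subsection{The two-point blow-up}\label{model}

Rescaling $\omega$, we assume $a=1$. Write points of $\C^n$ as $(x,w)$ with $x=(x_1,\dots,x_{n-1})$. Let $Z$ be the complex blow-up at $(0,c_1)$ and $(0,c_2)$, where $c_1=-2$ and $c_2=2$. Denote the exceptional divisors by $E_j$ and the class of a line in $E_j$ by $\ell_j$.

Fix a smooth function $h$ on $[0,\infty)$ with $h'>0$, $h(0)=1$, and $h(\sigma)=\pi\sigma$ for $\sigma\geq1/2$. Over $|w-c_j|<1$, give $Z$ the K\"ahler form
\[
\tfrac{i}{2\pi}\partial\bar\partial F(\sigma),\qquad \sigma=|x|^2+|w-c_j|^2,\qquad\sigma F'(\sigma)=h(\sigma),
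\]
and use the flat form elsewhere. Then $\omega(\ell_j)=1$. In this region, the rotations of the $n$ coordinates $x_i$, $w-c_j$ have moment map
\begin{equation}\label{moment}
(I_1,\dots,I_n)=\frac{h(\sigma)}{\sigma}\big(|x_1|^2,\dots,|x_{n-1}|^2,|w-c_j|^2\big).
\end{equation}
The functions $I_1,\dots,I_{n-1}$ extend to the rest of $Z$ as $\pi|x_i|^2$.

For $r>3$, let $Z_r$ be the preimage of the ball of radius $r$. The manifold $X$ of Theorem \ref{main} is obtained by replacing a ball of radius $r$ in $M$ by $Z_r$. We will choose $r$ depending only on $n$ and set $\kappa_n=\pi r^2$.

\section{Proofs}

\subsection{Proof of Theorem \ref{main}--Part 1}

In this subsection $X$ is any closed connected symplectic manifold, and we prove Theorem \ref{general}.

\begin{lemma}\label{bars}
For every $\delta\in(0,\hbar)$ there are $N$ and a $C^0$-open neighborhood $\mathcal U$ of $\id$ in $\Ham(X)$ such that $g(T^\delta V_0(H))\leq N$ for all non-degenerate $H$ with $\phi_H\in\mathcal U$.
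\end{lemma}

\begin{proof}
We begin with the construction of \cite{BHS}. Fix $o\in X$. In product Darboux coordinates near $(o,o)$, the swap $(u,v)\mapsto(v,u)$ is unitary, so it is generated by a quadratic Hamiltonian. Cutting this off gives a function $S$ on $X\times X$ with $\max|S|<\delta/8$ whose time-one map $\theta$ is the swap near $(o,o)$.

For $\phi=\phi_H$, put
\[
\varkappa=(\phi\times\id)\,\theta\,(\phi\times\id)^{-1}\theta^{-1},\qquad\Psi=(\phi\times\phi^{-1})\varkappa^{-1}.
\]
If $\phi$ is $C^0$-close to $\id$, then $\varkappa=\phi\times\phi^{-1}$ on a fixed neighborhood of $(o,o)$. Hence $\Psi=\id$ on a fixed open ball $U$. Also $\Psi\to\id$ uniformly as $\phi\to\id$.

Choose a Morse function $f$ on $X\times X$ with all critical points in $U$. Scale it so that $\max|f|<\delta/8$ and the fixed points of $\phi_f$ are exactly the critical points, all non-degenerate. On $\phi_f^{-1}(U)$ we have $\Psi\phi_f=\phi_f$. On the compact complement, $\phi_f$ moves every point by a definite amount. So for $\phi$ in a suitable neighborhood $\mathcal U$, the map $\Psi\phi_f$ is non-degenerate and has $\#\mathrm{Crit}(f)$ fixed points.

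The map $\varkappa^{-1}$ is the product of $\theta$ and a conjugate of $\theta^{-1}$. Therefore $\Psi\phi_f$ is generated by a Hamiltonian $G$ with
\[
\textstyle\int_0^1\max|G_\tau-(H\oplus\overline H)_\tau|\,d\tau<3\delta/8 .
\]
By (F2) and (A3), $g(T^\delta V_0(H\oplus\overline H))\leq\#\mathrm{Crit}(f)$. By (F4), (A2) and \eqref{tensor},
\[
n_\delta(C(H))\,n_\delta(C(\overline H))=n_\delta(C(H\oplus\overline H))\leq2\#\mathrm{Crit}(f).
\]
Since $n_\delta(C(\overline H))\geq\dim H^*(X)\geq1$, we can take $N=2\#\mathrm{Crit}(f)$.
\end{proof}

The next estimate replaces the action--index argument of the monotone case.

\begin{prop}\label{key}
Let $e_t=O(T^{-K})$ be a family of field factors, and let $H$ be non-degenerate. Suppose that $g(T^\delta V_0(H))\le N$ and $g(T^\delta V_0(\overline H))\leq N$. Then
\[
|\zeta_t(H)-\zeta_0(H)|\leq(20N+10)K\quad\text{whenever }\nu(t)>2\delta .
\]
\end{prop}

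\begin{proof}
Let $p$ and $q$ be the actions of $T^Ke_t$ and $T^K(1-e_t)$ on $V=V_t(H)$. They satisfy
\[
p+q=T^K,\qquad pq=0,\qquad p^2=T^Kp .
\]

\emph{Step 1: $T^Kp$ annihilates the torsion of $V$.} This is the argument of \cite{KS,Sh}. Lift $T^{\rho_t(H)}\mathrm{PSS}(e_t)$ to $u\in V$, and $T^{\rho_t(\overline H)}\mathrm{PSS}(e_t)$ to $\bar u\in V_t(\overline H)$. Since $V_t(0)$ is torsion-free, we have $\bar uu=T^{\rho_t(H)+\rho_t(\overline H)}e_t$, and $v\bar u=0$ for every torsion element $v\in V$. Hence $v(\bar uu)=0$. By \eqref{dual}, $T^{2K}e_t$ annihilates $v$.

\smallskip
\emph{Step 2: a complex with bars of bounded length.} Let $q_t$ be a chain map inducing $q$, with entries in $\Lambda_0[[t]]$. Its cone is $C(H)\oplus C(H)$ with differential
\[
d_t(u,v)=(\partial_tu+q_tv,-\partial_tv).
\]
The homology $\widehat V_t$ of the cone fits into an exact sequence
\begin{equation}\label{ses}
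0\to V/qV\to\widehat V_t\to\ker q\to0 .
\end{equation}
Both outer terms have rank one. Thus $d_t$ has rank $k=\rank C(H)-1$ for every $t\in\Lambda_+$.

If $v\in\ker q$ is torsion, then $T^{2K}v=T^Kpv=0$. If $v$ is torsion modulo $qV$, then $pv$ is torsion. Hence $T^{2K}pv=T^Kp(pv)=0$, and $T^{3K}v=T^{2K}qv\in qV$. So $T^{5K}$ annihilates the torsion of $\widehat V_t$. In other words, the exponents $\beta_j(t)$ of $d_t$ are at most $5K$.

By (A3) and \eqref{ses}, $g(T^{2\delta}\widehat V_0)\leq2N$. So at most $2N$ exponents of $d_0$ exceed $2\delta$. If $\nu(t)>2\delta$, then $d_t$ and $d_0$ have the same exponents in $[0,2\delta]$, by (A2). They have the same rank, hence also the same number of remaining exponents. Writing $\Sigma$ for the sum of the common exponents in $[0,2\delta]$, we obtain
\begin{equation}\label{total}
\Sigma\leq\sum_j\beta_j(t)\leq\Sigma+10NK\qquad(\nu(t)>2\delta).
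\end{equation}

\smallskip
\emph{Step 3: the cone determines $\rho_t$ up to $3K$.} Let $\xi_t$ be the PSS cycle of $e_t$, placed in the first summand of the cone. It is a bounded series by (F1), and its class in $\widehat V_t\otimes\Lambda$ is non-zero. Let $\widehat\rho_t$ be the least $\lambda$ for which $T^\lambda[\xi_t]$ lies in the image of $\widehat V_t$. Clearly $\widehat\rho_t\leq\rho_t(H)$.

Conversely, suppose that $\hat v\in\widehat V_t$ maps to $T^\lambda[\xi_t]$. The image of $\hat v$ in $\ker q$ is torsion, so $T^{2K}\hat v$ comes from some $v\in V$. In $V\otimes\Lambda$ we have $v=T^{2K+\lambda}\mathrm{PSS}(e_t)$ modulo the image of $q$. Therefore $pv=T^{3K+\lambda}\mathrm{PSS}(e_t)$. Together with \eqref{minor}, this gives
\begin{equation}\label{cone}
\rho_t(H)-3K\ \leq\ \widehat\rho_t=\sum_j\beta_j(t)-v_{k+1}(d_t\,|\,\xi_t)\ \leq\ \rho_t(H).
\end{equation}

\smallskip
\emph{Step 4: comparison with a generic parameter.} Fix $t\neq0$ with $s=\nu(t)>2\delta$. The minors in \eqref{cone}, for $H$ and for $\overline H$, are finitely many bounded series. Choose $t'=cT^s$ such that (A1) holds for all of them, and put $K'=(10N+3)K$. For $u\in\{0,t\}$, the estimates \eqref{total} and \eqref{cone} yield
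\[
\rho_u(H)\leq\rho_{t'}(H)+K',\qquad\rho_u(\overline H)\leq\rho_{t'}(\overline H)+K'.
\]
Using \eqref{dual} twice, we turn the second inequality into a reverse bound:
\[
\rho_{t'}(H)\leq2K-\rho_{t'}(\overline H)\leq2K+K'-\rho_u(\overline H)\leq2K+K'+\rho_u(H).
\]
Thus $|\rho_t(H)-\rho_0(H)|\leq2K'+2K$, and \eqref{hom} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Put $\mu=\zeta_t-\zeta_0$ and choose $0<\delta<\min(\hbar,\nu(t)/2)$. Take $\mathcal U$ from Lemma \ref{bars}, and shrink it so that $\mathcal U=\mathcal U^{-1}$. Proposition \ref{key} bounds $|\mu(H)|$ uniformly over all non-degenerate $H$ with $\phi_H\in\mathcal U$. By approximation, the bound holds on the entire preimage of $\mathcal U$ in $\widetilde{\Ham}(X)$.

This preimage contains $\pi_1\Ham(X)$, so homogeneity forces $\mu$ to vanish there. That subgroup is central, and homogeneous quasimorphisms are additive on commuting elements. Hence $\mu$ descends to $\Ham(X)$. It is $C^0$-continuous by Proposition \ref{shtern} and $1$-Lipschitz by \eqref{lip}.
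\end{proof}

\subsection{Tori and bounding cochains}

We first work in the local model $Z$.

\begin{lemma}\label{tori}
There are pairwise disjoint Lagrangian tori $L_s\subset Z\setminus(E_1\cup E_2)$, for $0<s<\frac1{n-1}$, which lie in one compact set and have the following properties.
\begin{enumerate}
\item There are classes $B_1,\dots,B_n\in H_2(Z,L_s)$ whose boundaries form a basis of $H_1(L_s)$, with $B_i\cdot E_j=0$ and
\[
\omega(B_i)=\tfrac1{n-1}\quad(i<n),\qquad\omega(B_n)=\tfrac1{n-1}-s .
\]
\item Every non-constant stable holomorphic disc on $L_s$ has Maslov index at least two. Those of index two are smooth and regular. Their classes are $B_1,\dots,B_{n-1}$ and
\[
B_S=B_n+|S|(B_1+\dots+B_{n-1})-\sum_{j\in S}\ell_j,\qquad S\subset\{1,2\},
\]
and $n_B=1$ for each of them.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $w\neq c_1,c_2$, the sum $I_1+\dots+I_{n-1}$ increases strictly from $0$ to $\infty$ with $|x|$. So over $w$, the level $I_1=\dots=I_{n-1}=\frac1{n-1}$ is given by $|x_i|=\varrho(w)$, where $\varrho$ is smooth and positive. Let $D$ be a filled ellipse with foci $c_1,c_2$, and put
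\[
L=\{w\in\partial D,\ |x_1|=\dots=|x_{n-1}|=\varrho(w)\}.
\]
This torus is a one-parameter family of orbits in a level of the moment map, so it is Lagrangian.

\emph{Areas.} For $i<n$, let $B_i$ be the class of the disc in which only $x_i$ varies. Its area is $I_i=\frac1{n-1}$. Let $f$ be a holomorphic function on $D$ without zeros such that $|f|=\varrho$ on $\partial D$. Let $B_n$ be the class of $w\mapsto(f(w),\dots,f(w),w)$.

Let $\Omega$ be the pullback of $\omega$ by $w\mapsto(\varrho(w),\dots,\varrho(w),w)$. It is the standard area form outside the unit discs around the $c_j$. Inside them it is $dI_n\wedge d\vartheta$, where $2\pi\vartheta=\arg(w-c_j)$. On our level, \eqref{moment} gives
\[
I_n=h(\sigma)-1,\qquad|w-c_j|^2=\sigma\big(1-1/h(\sigma)\big).
\]
So $I_n$ increases with $|w-c_j|$ and tends to $0$ at $c_j$. Thus $\Omega$ is positive and has finite mass near $c_j$.

We may represent $B_n$ by replacing $f$ with the positive function that equals $\varrho$ outside small round discs around the $c_j$ and is constant on these discs. Each flat cap has area equal to the value of $I_n$ on its boundary, which is the integral of $\Omega$ over the small disc. Hence $\omega(B_n)=\int_D\Omega$. This takes every positive value once as $D$ runs through the confocal ellipses. Define $L_s$ by $\int_D\Omega=\frac1{n-1}-s$.

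\emph{Discs.} Let $u$ be a non-constant holomorphic disc on $L$. The function $w\circ u$ maps to $D$ with some degree $d_n\geq0$. For $i<n$, the function $(x_i/f(w))\circ u$ is a Blaschke product of some degree $d_i$. The number $k_j=u\cdot E_j$ counts the common zeros of $w\circ u-c_j$ and all these Blaschke products. Therefore $k_j\leq d_n$, and $k_1+k_2\leq d_i$ for $i<n$. The class of $u$ is $\sum d_iB_i-k_1\ell_1-k_2\ell_2$. Since $c_1(TZ)(\ell_j)=n-1$,
\[
\mathrm{Maslov}(u)=2d_n+2\sum_{i<n}(d_i-k_1-k_2)\geq2 .
\]
Equality holds in two cases. Either $d_n=0$ and $u$ has class $B_i$, or $d_n=1$ and all the Blaschke products vanish exactly, and simply, over $\{c_j:j\in S\}$ for some $S$. In each class there is one disc through each point of $L$.

Non-constant spheres lie in $E_1\cup E_2$, have positive Chern number, and miss $L$. So stable discs of index two have no bubbles.

Finally, let $g_S$ be the Blaschke product on $D$ with zeros $c_j$, $j\in S$. Along a disc of class $B_S$, use as coordinates the functions $x_i/(f(w)g_S(w))$ and a Riemann map of $D$. Along a disc of class $B_i$, use these coordinates with $S=\emptyset$. They identify $L$ with the standard product torus, preserving the standard spin structure, and they identify the disc with a coordinate disc. Hence the disc is regular and counts with sign $+1$ \cite{Cho1}.
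\end{proof}

The following algebraic lemma will take care of the discs in $X$ that leave the model.

\begin{lemma}\label{cliff}
There is $C=C(n)>0$ such that the following holds for $R>3C$. Let $\{\m_k\}$ be a $\Z/2$-graded unital filtered $A_\infty$-structure on $A=H^*(T^n;\Lambda_0)$, with $\m_2$ equal to the signed wedge product modulo $\Lambda_+$. Suppose that, modulo $T^R$,
\[
\m_0\in\Lambda_0\cdot1,\qquad\m_1(\chi_i)=0,\qquad\m_2(\chi_i,\chi_j)+\m_2(\chi_j,\chi_i)=Q_{ij}\cdot1,
\]
where $Q$ is a symmetric matrix over $\Lambda_0$ with $\nu(\det Q)\leq2$. Then there is a weak bounding cochain $b=O(T^{R-C})$ with $\m_1^b=0$.
\end{lemma}

\begin{proof}
We make the usual sign changes that turn $\m_1$ and $\m_2$ into a differential and a product. Modulo $T^R$, the curvature drops out of the $A_\infty$-relations, so $\m_1$ is a derivation. The ordered monomials in the $\chi_i$ form a basis of $A$. Hence, modulo $T^R$, $\m_1$ vanishes and $\m_2$ is associative. This basis identifies $A$ with the Clifford algebra of $\pm Q$, in such a way that $\m_2$ is the Clifford product plus $O(T^R)$.

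Let $\ad$ denote the Clifford supercommutator. For an odd endomorphism $d$, put
\[
\Delta d(u,v)=d(uv)-d(u)v-(-1)^{|u|}u\,d(v).
\]
Diagonalize $Q$ over $\Lambda_0$ and rescale the generators by scalars with valuations in $[-1,0]$. This identifies $A\otimes\Lambda$ with $\mathrm{Cl}_n(\C)\otimes\Lambda$, changing valuations by an amount bounded in terms of $n$. The supercenter of $\mathrm{Cl}_n(\C)$ is $\C$, and each of its odd derivations is $\ad b$ for a unique odd $b$. By linear algebra over $\C$, there are therefore $C=C(n)$ and a linear map $\Pi$ from odd endomorphisms to odd elements such that:
\begin{enumerate}
\item[(i)] $\Pi(\ad b)=b$ and $\nu(\Pi d)\geq\nu(d)-C$;
\item[(ii)] $\nu(c)\geq\nu(\ad c)-C$ for even $c$ with no component along $1$;
\item[(iii)] $\nu(d)\geq\nu(\Delta d)-C$ whenever $\Pi d=0$.
\end{enumerate}

Up to an overall sign, $\m_1^b$ is the sum of $\ad b$, terms with coefficients $O(T^R)$, and terms of order at least two in $b$. By (i), the equation $\Pi\m_1^b=0$ is the fixed point equation of a contraction of $\{b\text{ odd}:\nu(b)\geq R-C\}$. Let $b$ be its solution. Put $d=\m_1^b$, and let $c$ be $\m_0^b$ with its component along $1$ removed. Then $\nu(d)\geq R-C$, and $\m_2^b$ is the Clifford product plus $O(T^{R-C})$.

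By unitality, only the part $c$ of the curvature enters the $A_\infty$-relations with one and two inputs. These relations give
\[
\nu(\ad c)\geq\min\{2\nu(d),\ \nu(c)+R-C\},\qquad
\nu(\Delta d)\geq\min\{\nu(c),\ \nu(d)+R-C\}.
\]
Since $R>2C$, (ii) and (iii) imply $\nu(c)\geq2\nu(d)-C$ and $\nu(d)\geq\nu(c)-C$. If $d\neq0$, it follows that $\nu(d)\leq2C<R-C$, a contradiction. So $d=0$, and then $c=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}--Part 2}

Choose $r_0>3$, depending only on $n$, such that $Z_{r_0}$ contains all the $L_s$. For $r>r_0$, give $X$ a compatible almost complex structure extending that of $Z_r$. Consider a connected holomorphic curve that meets $Z_{r_0}$, has its boundary (if any) in $Z_{r_0}$, and leaves $Z_r$. It crosses the flat shell between them, so by the monotonicity inequality its area is at least
\[
R=\pi(r-r_0)^2/4 .
\]
We fix $r$ so that $R>3C+10$, with $C$ as in Lemma \ref{cliff}. This defines $\kappa_n$. As bulk direction we take $\alpha=\PD(E_2)$, and we write $\epsilon=\PD(E_1)$.

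That an exceptional divisor produces field factors is known (see \cite{Ush}). We need a version with parameters and estimates.

\begin{lemma}\label{idem}
For each of the $n-1$ roots of $\lambda^{n-1}=(-1)^nT$ there is a family of field factors $e_t^\lambda$, and
\begin{equation}\label{sum}
\sum_\lambda\lambda\,e_t^\lambda=\epsilon+(-1)^nT^{-1}\epsilon^n+O(T^{R-6}),
\end{equation}
where $\epsilon^n=\pm\PD(\mathrm{pt})$ is the cup power.
\end{lemma}

\begin{proof}
Let $A_t$ be quantum multiplication by $\epsilon$. Only curves meeting $E_1$ contribute to it, and those of area less than $R$ lie in $E_1$. Their invariants depend only on the restrictions of the insertions to $E_1$. For $d\geq1$, the invariant $\langle\epsilon,\epsilon^j,\epsilon^k\rangle_{d\ell_1}$ can be non-zero only if $j,k\leq n-1$ and $1+j+k=n+d(n-1)$. This forces $d=1$ and $j=k=n-1$. Lines in $E_1$ are regular, and $\epsilon$ restricts to minus the hyperplane class, so this invariant equals $-1$.

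Thus $A_t=A+O(T^R)$, where
\[
A\epsilon^j=\epsilon^{j+1}\quad(0\leq j\leq n-2),\qquad A\epsilon^{n-1}=\epsilon^n+(-1)^nT\epsilon,
\]
and $A$ kills all classes restricting to zero on $E_1$. It follows that $A^2(A^{n-1}-(-1)^nT)=0$ and that each $\lambda$ is a simple eigenvalue of $A$. Its rank-one spectral projector is $P_\lambda(A)$, where
\[
P_\lambda(u)=\frac1{n-1}\sum_{j=n}^{2n-2}(u/\lambda)^j .
\]

The series $u_\lambda=P_\lambda(A_t)1$ is $O(T^{-2})$, and multiplication by it is $P_\lambda(A_t)=P_\lambda(A)+O(T^{R-2})$. Hence $u_\lambda*_tu_\lambda-u_\lambda=O(T^{R-4})$. The binomial series for $*_t$ then defines an idempotent
\[
e_t^\lambda=\tfrac12+\big(u_\lambda-\tfrac12\big)*_t\big(1+4(u_\lambda*_tu_\lambda-u_\lambda)\big)^{-1/2}=u_\lambda+O(T^{R-6}).
\]
It is a bounded series. For each $t\in\Lambda_+$, multiplication by it is a projector with trace $1+O(T^{R-6})$, so it has rank one. Finally, $\sum_\lambda\lambda P_\lambda(u)=(-1)^nT^{-1}u^n$, which gives \eqref{sum}.
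\end{proof}

\begin{prop}\label{super}
Let $0<s<\frac1{n-1}$ and $t=T^s$. Then $L_s$ is superheavy for $e_t^\lambda$ for at least one $\lambda$.
\end{prop}

\begin{proof}
Stable discs on $L_s$ of area less than $R$ lie in $Z_r$, so Lemma \ref{tori} describes them. Put $y_i=y^{B_i}$, $Y=T^{-1}y_1\cdots y_{n-1}$ and $z=e^t$. Then \eqref{low} and \eqref{co} hold with
\[
W=y_1+\dots+y_{n-1}+y_n(1+Y)(1+zY).
\]
Choose $y\in\Lambda$ with $y^{n-1}=-T$, and set
\[
y_1=\dots=y_{n-1}=y,\qquad y_n=\frac y{1-z}.
\]
Since $\nu(1-z)=s$, we have $\nu(y_i)=\omega(B_i)$ for all $i$. So these values are realized by a local system with holonomy in $\Lambda_0^\times$.

At this point $Y=-1$. Hence $\partial_nW=0$, and $\partial_iW=y-y_n(1-z)=0$ for $i<n$. For $i,j<n$, the Hessian $Q$ has entries
\[
Q_{ij}=y\delta_{ij}+(3z-1)y_n,\qquad Q_{in}=-y,\qquad Q_{nn}=0 .
\]
Adding multiples of the last row to the other rows removes the terms $(3z-1)y_n$. We find $\det Q=-(n-1)y^n$, which has valuation $\frac n{n-1}\leq2$. Lemma \ref{cliff} provides a weak bounding cochain $b=O(T^{R-C})$ whose Floer cohomology is all of $H^*(L_s;\Lambda)$.

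The Maslov two classes meeting $E_1$ are the $B_S$ with $1\in S$. So \eqref{co} gives
\[
\CO(\epsilon)=\pm y_n(Y+zY^2)\cdot1+O(T^{R-C})=\mp y\cdot1+O(T^{R-C}).
\]
The class $\epsilon^n$ has a representative supported outside $Z_r$, so $\CO(\epsilon^n)=O(T^R)$. Since $\nu(y)\leq1$, the image of \eqref{sum} under $\CO$ is non-zero. Hence $\CO(e_t^\lambda)\neq0$ for some $\lambda$, and Theorem \ref{heavy} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are finitely many $\lambda$. So one of them works in Proposition \ref{super} for a set $\mathcal S$ of parameters with the cardinality of the continuum. Let $\zeta_t$ be the quasimorphisms of the family $e_t^\lambda$. Fix $s_0\in\mathcal S$ and put
\[
\mu_s=\zeta_{T^s}-\zeta_{T^{s_0}},\qquad s\in\mathcal S\setminus\{s_0\}.
\]
By Theorem \ref{general}, each $\mu_s$ descends to $\Ham(X)$ and is $C^0$-continuous. It is $1$-Lipschitz by \eqref{lip}.

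Let $s_1,\dots,s_k\in\mathcal S\setminus\{s_0\}$ be distinct. The tori are disjoint, so there are functions $F_j$ equal to $1$ on $L_{s_j}$ and to $0$ on $L_{s_i}$ for $0\leq i\leq k$, $i\neq j$. The mean value of $F_j$ cancels in the difference defining $\mu_s$. Superheaviness therefore gives
\[
\mu_{s_i}(\phi_{F_j})=F_j|_{L_{s_i}}-F_j|_{L_{s_0}}=\delta_{ij}.
\]
Thus the $\mu_s$ are linearly independent.
\end{proof}

\subsection{Proof of Application}

\begin{proof}[Proof of Corollary \ref{app}]
The extensions exist by Proposition \ref{shtern}. A linear combination of them that is a homomorphism vanishes on the perfect group $\Ham(X)$, so its coefficients are zero. Their coboundaries are therefore linearly independent in second bounded cohomology. Each extension is continuous, non-constant and conjugation invariant, so no conjugacy class is dense.

For any $c>0$, the set $\{\mu_s>c\}$ is $C^0$-open, and it is non-empty by homogeneity. All its elements have Hofer distance greater than $c$ from the identity.
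\end{proof}

\end{document}
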